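\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dfn}{\doteqdot}

\title[The inverse mean curvature vector flow]
{Existence and uniqueness for the inverse mean curvature vector flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in an arbitrary spacetime, a smooth solution of the inverse mean
curvature vector flow with closed leaves is determined by any one leaf, that the
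surfaces from which a solution starts form a dense but meagre set, and that every
solution on a compact interval survives small perturbations of the metric. The same
holds for all spacelike uniformly expanding flows. The perturbation theorem extends to
solutions of the inverse mean curvature vector flow which exist for all time and become
round, and it follows that every asymptotically flat spacetime contains one.
\end{abstract}
\maketitle

Let $(M^{n+2},g)$ be a smooth time-oriented Lorentzian manifold and $\Sigma^n$ a closed
connected manifold. Call an immersion of $\Sigma$ into $M$ \emph{admissible} if it is
spacelike and its mean curvature vector satisfies $|H|^2\dfn g(H,H)>0$. Our sign is such
that $H$ points inward on a round sphere. Put $\nu\dfn-H/|H|$, and let $\nu^*$ be the
future unit normal orthogonal to $\nu$. This paper concerns the equation
\begin{equation}\label{eq:flow}
  \frac{\partial F}{\partial t}=\frac{\nu+c(t)\,\nu^*}{|H|},
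\end{equation}
where $c:\RR\to(-1,1)$ is a given smooth function. A \emph{solution} on an interval $I$ is
a smooth map $F:\Sigma\times I\to M$ which satisfies \eqref{eq:flow} and whose
\emph{leaves} $F(\cdot,t)$ are admissible. For $c\equiv0$ the velocity is $-H/|H|^2$, and
\eqref{eq:flow} is the \emph{inverse mean curvature vector flow}.

The interest of \eqref{eq:flow} is that, for $n=2$ and under the dominant energy
condition, the Hawking mass of the leaves is nondecreasing; see Frauendiener
\cite{Frauendiener}, Malec--Mars--Simon \cite{MMS}, and Bray--Hayward--Mars--Simon
\cite{BHMS}, who call these flows \emph{uniformly expanding}. They are thus the spacetime
counterparts of the flow with which Huisken and Ilmanen \cite{HI} proved the Riemannian
Penrose inequality. However, as Huisken and Ilmanen observed for $c\equiv0$ and as is shown
in \cite{BHMS} in general, the system is parabolic in one normal direction and backward
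parabolic in another.

The local existence of such flows was singled out as an open problem in \cite{BHMS}, and
the lack of an existence theory is noted again in \cite{BJ} and \cite{HW}. On the strength
of the symbol, most initial surfaces are expected to have no solution. The known solutions
come from symmetry, from totally geodesic slices, or from the work of Xu \cite{Xu}, who
obtained examples without symmetry by adapting the metric to a foliation, and who asked
whether a given spacetime contains a surface from which the flow exists for all time.
There are existence theorems for related scalar equations, both inside a fixed slice
\cite{Moore}, \cite{HW} and for the slice itself \cite{Ellithy}. We know of no earlier
existence or uniqueness theorem for the coupled system \eqref{eq:flow} in a general
spacetime.

Our first two results settle the smooth initial value problem. They require no symmetry,
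analyticity, field equation, or energy condition.

\begin{theorem}\label{thm:unique}
If two solutions of \eqref{eq:flow} on an interval $I$ agree at one time $t_0\in I$, then
they agree on all of $\Sigma\times I$.
\end{theorem}

Let $\mc{A}$ be the set of smooth admissible immersions. It is open in
$C^\infty(\Sigma,M)$, and so is a Baire space.

\begin{theorem}\label{thm:dense}
The set $\mc{S}\subset\mc{A}$ of initial values of solutions of \eqref{eq:flow} on
intervals $[0,\tau]$, $\tau>0$, is dense in $\mc{A}$ and is meagre.
\end{theorem}

In particular, there are solutions arbitrarily near every admissible surface in every
spacetime. Remark \ref{rem:example} gives explicit surfaces outside $\mc{S}$. One might
suspect from Theorem \ref{thm:dense} that a long-lived solution is an accident of the
metric. This is never the case.

\begin{theorem}\label{thm:compact}
Let $F$ be a solution of \eqref{eq:flow} on $[0,T]$, and $\mc{K}$ a compact neighborhood
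of its image. If $\gt$ is a smooth Lorentzian metric and
$\epsilon\dfn\|\gt-g\|_{C^{n+5}(\mc{K})}$ is sufficiently small, then $(M,\gt)$ contains a
solution on $[0,T]$ whose leaves are, after reparametrization, within $O(\epsilon)$ of
those of $F$ in $C^2$.
\end{theorem}

Here $T$ is arbitrary and no nondegeneracy is asked of $F$. To treat $T=\infty$, say that
$g$ has an \emph{asymptotically flat end of order} $\delta>0$ if $M$ contains a coordinate
region
\[
 \mc{W}=\{(x^0,x)\in\RR\times\RR^{n+1}:\ |x|>R_0,\ |x^0|<\theta|x|\},\qquad R_0,\theta>0,
\]
on which $|\partial^k(g-\eta)|\le C_k|x|^{-\delta-k}$ for all $k\ge0$, where $\eta$ is the
Minkowski metric. A solution $F:S^n\times[0,\infty)\to M$ is \emph{asymptotically round}
if its leaves eventually lie in $\mc{W}$ and, for some $R>0$, the maps
$R^{-1}e^{-t/n}F(\cdot,t)$ converge in $C^\infty$, after reparametrization, to the unit
sphere of $\{x^0=0\}$.

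\begin{theorem}\label{thm:infinite}
Let $c\equiv0$, let $g$ have an asymptotically flat end $\mc{W}$ of order $\delta$, and let
$F$ be an asymptotically round solution. There is a compact set $\mc{K}\subset M$ with the
following property. Suppose that the smooth Lorentzian metric $\gt$ is asymptotically flat
of order $\delta$ in the same coordinates, and that
\[
 \|\gt-g\|_{C^{n+5}(\mc{K})}\le\epsilon,\qquad
 |\partial^k(\gt-g)|\le\epsilon|x|^{-\delta-k}\ \text{ on $\mc{W}$ for } k\le n+5,
\]
with $\epsilon$ sufficiently small. Then $(M,\gt)$ contains an asymptotically round
solution whose initial leaf is within $O(\epsilon)$ of that of $F$ in $C^2$.
\end{theorem}

By scaling, this answers Xu's question for asymptotically flat spacetimes.

\begin{corollary}\label{cor:af}
Every spacetime with an asymptotically flat end contains an asymptotically round solution
of the inverse mean curvature vector flow, defined for all $t\ge0$.
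\end{corollary}

We do not construct weak solutions or solutions issuing from a horizon, and we make no
claim about the Penrose inequality.

The central tool is Theorem \ref{thm:ineq}, a uniqueness theorem for differential
inequalities in which each component may diffuse in its own direction of time. We apply it
twice. Applied to the difference of two solutions, it gives Theorem \ref{thm:unique}; as in
Kotschwar's treatment of the Ricci flow \cite{Kotschwar}, only a closed system of
inequalities is needed, and no auxiliary flow has to be solved. Applied to the adjoint of
the linearized equation, it shows that every obstruction to perturbing a solution can be
removed by moving the initial leaf. Its proof adapts the weighted energy estimates for
backward uniqueness of \cite{LM}, \cite{LP}, \cite{AN}. The device of prescribing one
component initially and the other terminally is familiar from mean field games (see
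\cite{CGM}), and the Fredholm argument on a half-line is of the kind used in \cite{LMcO}.

\section{Preliminaries}

Fix a Riemannian metric on $\Sigma$. The symbols $\nabla$ and $\dv$, the Sobolev spaces
$H^k$, and the $L^2$ norm $\|\cdot\|$ and product $\langle\cdot,\cdot\rangle$ refer to it.
We write maps into $\RR^2$ as $w=(w^+,w^-)$, and put $J\dfn\operatorname{diag}(1,-1)$ and
$z\dfn(w,\nabla w,\nabla^2w)$. Throughout, $m\dfn n+3$, so that $H^{m+1}\subset C^3$.

\subsection{The equation for a graph}\label{ssec:graph}
On a fixed normal plane, the right side of \eqref{eq:flow} is a smooth function $V$ of
$H$. Under a variation $\dot H=p\nu+p^*\nu^*$, the variations of $|H|$, $\nu$, and $\nu^*$
are $-p$, $-p^*\nu^*/|H|$, and $-p^*\nu/|H|$. Hence, in the basis $(\nu,\nu^*)$,
\[
 DV=\frac1{|H|^2}\begin{pmatrix}1&-c\\ c&-1\end{pmatrix}.
\]
With $s\dfn\sqrt{1-c^2}$ and $\mu\dfn s/|H|^2$, this matrix has eigenvalues $\pm\mu$ and
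corresponding eigenvectors
\[
 e_+\dfn\nu+\frac{c}{1+s}\,\nu^*,\qquad e_-\dfn\frac{c}{1+s}\,\nu+\nu^*.
\]
The first is spacelike and the second timelike.

Let $F(\cdot,t)$ be any smooth family of admissible immersions and $r(t)$ a smooth positive
function; we take $r\equiv1$ except in Section \ref{sec:infinite}. Define the
\emph{chart along $F$} by
\[
 \Psi(x,t,w)\dfn\exp_{F(x,t)}\bigl(r(t)(w^+e_++w^-e_-)\bigr),
\]
and, for a map $w(x,t)$, put $F_w(x,t)\dfn\Psi(x,t,w(x,t))$. On a compact time interval
there is $\rho>0$ such that $F_w(\cdot,t)$ is admissible whenever $|z|\le\rho$. Its induced
metric $\gamma$, and the isomorphism $\Pi y\dfn(D_w\Psi\,y)^\perp$ from $\RR^2$ to its
normal plane, are smooth functions of $(x,t,w,\nabla w)$. Moreover,
\[
 H=\Pi\bigl(\gamma^{ij}\nabla_i\nabla_jw+h\bigr),\qquad
 (\partial_tF_w)^\perp=\Pi\,\partial_tw+(\partial_t\Psi)^\perp,
\]
where $h$ is another such function. Thus $(\partial_tF_w)^\perp=V(H)$ is equivalent to
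\begin{equation}\label{eq:graph}
 \partial_tw=\Phi(x,t,z)\dfn G\bigl(x,t,w,\nabla w,\gamma^{ij}\nabla_i\nabla_jw\bigr),
\end{equation}
where $G(x,t,w,\nabla w,q)\dfn\Pi^{-1}[V(\Pi(q+h))-(\partial_t\Psi)^\perp]$. Up to this
point we have used only that $D_w\Psi$ is transverse to the leaves. The choice of $e_\pm$
gives in addition
\begin{equation}\label{eq:symbol}
 \partial_qG(x,t,0,0,0)=\mu J.
\end{equation}

A smooth solution of \eqref{eq:graph} yields a solution of \eqref{eq:flow} with the same
initial leaf, on composing $F_w$ with the diffeomorphisms which cancel its tangential
velocity. Conversely, $(x,w)\mapsto\Psi(x,t,w)$ is a local diffeomorphism near $w=0$. So a
solution of \eqref{eq:flow} whose leaves are $C^2$-close to those of $F$ has the form
$F_w(\varphi_t(x),t)$, where the $\varphi_t$ are diffeomorphisms close to the identity and
$w$ solves \eqref{eq:graph} with $z$ small. If $F$ itself solves \eqref{eq:flow} up to
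tangential motion, then $\Phi(x,t,0)=0$.

Let $\gamma_0$ be the metric induced by $F$, and set $a\dfn\mu\gamma_0^{-1}$. We will use
the linearized operator and a decoupled model of it,
\[
 Lw\dfn\partial_tw-\partial_z\Phi(x,t,0)\,z,\qquad
 Pw\dfn\partial_tw-J\bigl(\dv(a\nabla w)-w\bigr).
\]
By \eqref{eq:symbol}, $L-P$ is an operator of first order in the space variables.

\subsection{Linear estimates}
Let $I=[t_0,t_1]$ or $I=[t_0,\infty)$. For integers $k\ge-1$, let $\Y^k\dfn L^2(I;H^k)$, and
let $\X^k$ be the space of $w\in\Y^{k+2}$ with $\partial_tw\in\Y^k$. Such a $w$ is
continuous into $H^{k+1}$ and, if $I$ is unbounded, tends to zero there as $t\to\infty$. We
use the norm
\[
 \|w\|_{\X^k}\dfn\|w\|_{\Y^{k+2}}+\|\partial_tw\|_{\Y^k}+\sup_I\|w\|_{H^{k+1}}.
\]
Put $\B w\dfn(w^+(t_0),w^-(t_1))$, omitting the second entry if $I$ is unbounded, and let
$\X^k_0$ be the kernel of $\B$ in $\X^k$. For the rest of this section we assume that $a$
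is uniformly positive definite, and that $a$ and $\Phi$ are bounded together with all their
derivatives for $|z|\le\rho$. Constants may depend on these bounds.

\begin{lemma}\label{lem:model}
For each $k\ge-1$, the map $(P,\B):\X^k\to\Y^k\times H^{k+1}$ is an isomorphism, and the
norm of its inverse is bounded independently of $I$.
\end{lemma}
\begin{proof}
After reversing time in the second component, both components satisfy a scalar equation
$\partial_tu-\dv(a\nabla u)+u=f$, with either a prescribed initial value or decay at
$t=-\infty$. Integration by parts gives, for some $\kappa>0$ and each $j\ge1$,
\begin{gather*}
 \tfrac{d}{dt}\|u\|^2+\kappa\|u\|_{H^1}^2\le C\|f\|_{H^{-1}}^2,\\
 \tfrac{d}{dt}\|\nabla^ju\|^2+\kappa\|\nabla^{j+1}u\|^2
 \le C_j\bigl(\|f\|_{H^{j-1}}^2+\|u\|_{H^j}^2\bigr).
\end{gather*}
Integrating these in turn, and estimating $\partial_tu$ from the equation, gives the bound
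and uniqueness. Existence for the initial value problem is classical. On an interval
unbounded below, take a weak limit of the solutions which vanish at times tending to
$-\infty$.
\end{proof}

Since $L-P$ has order one, Lemma \ref{lem:model}, induction on $k$, and interpolation show
that if $w\in\X^0_0$ and $Lw\in\Y^k$, $k\ge0$, then $w\in\X^k$ and
\begin{equation}\label{eq:linreg}
 \|w\|_{\X^k}\le C_k\bigl(\|Lw\|_{\Y^k}+\|w\|_{\Y^0}\bigr).
\end{equation}

\subsection{Nonlinear estimates and regularity}
Write \eqref{eq:graph} as $Lw=\Phi(\cdot,0)+Q(w)$, so that $Q$ vanishes to second order at
$z=0$. Let $k\ge m$, and let $w,\tilde w$ be small in $\X^k$. Then, with constants
independent of $I$,
\begin{align}
 \|Q(w)-Q(\tilde w)\|_{\Y^k}
 &\le C_k\bigl(\|w\|_{\X^k}+\|\tilde w\|_{\X^k}\bigr)\|w-\tilde w\|_{\X^k},\label{eq:Q}\\
 \|\Theta(\cdot,z)-\Theta(\cdot,\tilde z)\|_{\Y^k}
 &\le C_k\sup_t\|\Theta(\cdot,t,\cdot)\|_{C^{k+1}}\|w-\tilde w\|_{\X^k},\label{eq:Theta}
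\end{align}
for any smooth $\Theta(x,t,z)$ defined for $|z|\le\rho$. Indeed, each difference is
$z-\tilde z$ times a smooth function of $(x,t,z,\tilde z)$, which in the first case
vanishes at $z=\tilde z=0$. One applies Moser's product and composition inequalities
\cite[Ch.~13, \S3]{Taylor} at each time, and uses
$\|z\|_{\Y^k}+\sup|z|\le C\|w\|_{\X^k}$. The same argument proves \eqref{eq:Q} and
\eqref{eq:Theta} on $[0,\infty)$ for the weighted norms $\|e^{\sigma t}\cdot\|_{\X^k}$ and
$\|e^{\sigma t}\cdot\|_{\Y^k}$, $\sigma\ge0$.

The point of the next statement is that the estimate at $t_0$ involves no high norm of
$w^-(t_0)$. In it, $\Phi$ may be any function with the bounds assumed above.

\begin{proposition}\label{prop:reg}
There is $\epsilon_1>0$, depending only on $a$, with the following property. Let
$I=[t_0,t_1]$, and let $w\in\X^m(I)$ solve $\partial_tw=\Phi(x,t,z)$. Suppose that the
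coefficients $\Lambda^{ij}\dfn\partial\Phi/\partial(\nabla_i\nabla_jw)$, evaluated along
$w$, satisfy $|\Lambda-aJ|\le\epsilon_1$. Then $w$ is smooth for $t_0<t<t_1$. It is smooth
up to $t_0$ if $w^+(t_0)$ is smooth, and up to $t_1$ if $w^-(t_1)$ is smooth.

For $k\ge m$ and a closed interval $I'\subset[t_0,t_1)$, the norm $\|w\|_{\X^k(I')}$ is
bounded in terms of $k$, the distances between the endpoints of $I$ and $I'$,
$\|w\|_{\X^m(I)}$, and, if $t_0\in I'$, $\|w^+(t_0)\|_{H^{k+1}}$.
\end{proposition}
\begin{proof}
Put $D\dfn\Lambda-aJ$. Since $\nabla^3w$ is bounded, $N\dfn1+\sup|\nabla D|$ is finite. By
Lemma \ref{lem:model}, the operator $\mc{T}v\dfn(P,\B)^{-1}(D^{ij}\nabla_i\nabla_jv,0)$
satisfies
\[
 \|\mc{T}v\|_{\X^0}\le C\epsilon_1\|v\|_{\X^0},\qquad
 \|\mc{T}v\|_{\X^1}\le C\epsilon_1\|v\|_{\X^1}+CN\|v\|_{\X^0}.
\]
Take $\epsilon_1=1/(4C)$. Then $\mc{T}$ is a contraction on $\X^0$, and on $\X^1$ with the
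norm $\|\cdot\|_{\X^1}+4CN\|\cdot\|_{\X^0}$, so $1-\mc{T}$ is invertible on both spaces.
Consequently, if $v\in\X^0$, $Pv-D^{ij}\nabla_i\nabla_jv\in\Y^1$, and $\B v\in H^2$, then
$v\in\X^1$, with the corresponding estimate.

Suppose that $w\in\X^k$ on a subinterval of $I$, for some $k\ge m$. Let $\chi(t)$ be a
cutoff function on $I$ supported in that subinterval and vanishing near each endpoint of
$I$ at which we make no assumption on the data. Let $Z$ be a product of at most $k$ members
of a finite family of vector fields spanning $T\Sigma$. Then $v\dfn\chi Zw\in\X^0(I)$, and
\[
 \partial_tv-\Lambda^{ij}\nabla_i\nabla_jv=\chi'Zw+\chi f,\qquad
 f\dfn Z[\Phi(\cdot,z)]-\Lambda^{ij}\nabla_i\nabla_jZw.
\]
The derivatives of order $k+2$ cancel in $f$. Each remaining term is a smooth function of
$(x,t,z)$ times a possibly empty product of factors $\nabla^{j_i}\nabla^3w$ with
$\sum j_i\le k-2$. The terms of $\nabla f$ have the same form with $\sum j_i\le k-1$. As
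$\nabla^3w$ is bounded, the Gagliardo--Nirenberg inequalities give
$\|f\|_{H^1}\le C(1+\|w\|_{H^{k+2}})$. The operator $P-D^{ij}\nabla_i\nabla_j$ differs from
$\partial_t-\Lambda^{ij}\nabla_i\nabla_j$ by smooth terms of order at most one, so the
previous paragraph shows that $v\in\X^1$. Thus $w\in\X^{k+1}$ where $\chi=1$. Induction
gives the estimates and smoothness in $x$, and the equation gives smoothness in $t$.
\end{proof}

\section{The initial value problem}

\subsection{Reduction of uniqueness to a differential inequality}
\begin{proof}[Proof of Theorem \ref{thm:unique}]
The set of times at which the solutions $F$ and $\tilde F$ agree is closed, and we show
that it is open. Let $t_0$ belong to it, and use the chart along $F$. For $t\in I$ near
$t_0$ we have $\tilde F(x,t)=F_w(\varphi_t(x),t)$, where $w$ is a smooth solution of
\eqref{eq:graph}, $w(t_0)=0$, and $\varphi_{t_0}=\operatorname{id}$.

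Put $q\dfn\gamma^{ij}\nabla_i\nabla_jw$. Since $G(x,t,0,0,0)=0$ and $\nabla^2w$ is bounded,
\[
 \partial_tw=G(x,t,0,0,q)+O(|w|+|\nabla w|)
 =B\,\gamma_0^{ij}\nabla_i\nabla_jw+O(|w|+|\nabla w|),
\]
where $B(x,t)\dfn\int_0^1\partial_qG(x,t,0,0,\lambda q(x,t))\,d\lambda$. This matrix is
smooth and, by \eqref{eq:symbol}, equals $\mu J$ at $t_0$. For $t$ near $t_0$ its
eigenvalues are therefore simple and of opposite signs, and
$B=U\operatorname{diag}(\mu_+,-\mu_-)U^{-1}$ with smooth $\mu_\pm>0$ and a smooth matrix
$U$ close to the identity. The map $u\dfn U^{-1}w$ satisfies
\[
 \bigl|\partial_tu^\pm\mp\dv(\mu_\pm\gamma_0^{-1}\nabla u^\pm)\bigr|\le C(|u|+|\nabla u|),
 \qquad u(t_0)=0.
\]
By Theorem \ref{thm:ineq} below, $w=0$ near $t_0$, so
$\tilde F(x,t)=F(\varphi_t(x),t)$. Both velocities are normal, and hence
$\partial_t\varphi_t=0$.
\end{proof}

\subsection{Solutions with data at both ends}
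Let $F_0\in\mc{A}$. In this subsection and the next we use the chart along the constant
family $F(\cdot,t)=F_0$, $0\le t\le1$. Prescribing $\B w$ on $[0,\tau]$ means requiring
that the first leaf lie in a given timelike hypersurface and the last leaf in a given
spacelike one.

\begin{proposition}\label{prop:bvp}
For each $k\ge m$ there is $C_k$ such that, if $\tau$ and $\|\psi\|_{H^{k+1}}$ are
sufficiently small, \eqref{eq:graph} has exactly one solution on $[0,\tau]$ with
\[
 \B w=\psi,\qquad \|w\|_{\X^k}\le C_k\bigl(\sqrt\tau+\|\psi\|_{H^{k+1}}\bigr).
\]
If $\psi$ is smooth, then $w$ is smooth on $\Sigma\times[0,\tau]$.
\end{proposition}
\begin{proof}
The solutions are the fixed points of
\[
 \mc{N}(w)\dfn(P,\B)^{-1}\bigl((P-L)w+\Phi(\cdot,0)+Q(w),\ \psi\bigr).
\]
We have $\|\Phi(\cdot,0)\|_{\Y^k}\le C\sqrt\tau$ and
$\|(P-L)w\|_{\Y^k}\le C\sqrt\tau\sup_t\|w\|_{H^{k+1}}$. By Lemma \ref{lem:model} we can
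choose $C_k$ so that $\|\mc{N}(0)\|_{\X^k}\le b/2$, where
$b\dfn C_k(\sqrt\tau+\|\psi\|_{H^{k+1}})$. By \eqref{eq:Q}, the Lipschitz constant of
$\mc{N}$ on the closed ball of radius $b$ is at most $C(\sqrt\tau+b)\le1/2$. So $\mc{N}$
maps this ball to itself and has one fixed point there. Proposition \ref{prop:reg} applies
to it because $b$ is small.
\end{proof}

\subsection{Density and meagreness}
\begin{proof}[Proof of Theorem \ref{thm:dense}]
Given $F_0\in\mc{A}$ and $k\ge m$, take $\psi=0$ in Proposition \ref{prop:bvp}. Then
$F_w(\cdot,0)\in\mc{S}$ and $\|w(0)\|_{H^{k+1}}\le C_k\sqrt\tau$. Since $k$ is arbitrary
and $\tau$ may be as small as we like, $\mc{S}$ is dense.

To measure norms of maps, embed $M$ properly in a Euclidean space. Let $\mc{S}_j$ be the
set of initial values of solutions on $[0,1/j]$ whose $C^{m+2}$ norm on
$\Sigma\times[0,1/j]$ is at most $j$. Then $\mc{S}=\bigcup_j\mc{S}_j$. Suppose that the
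closure of some $\mc{S}_j$ contains an open neighborhood $\mc{U}$ of some $F_0\in\mc{A}$.

A solution $\tilde F$ as in the definition of $\mc{S}_j$ satisfies
$\|\tilde F(\cdot,t)-\tilde F(\cdot,0)\|_{C^2}\le Cjt$. After shrinking $\mc{U}$, we can
therefore find $\tau>0$ and $N$ with the following property: every such solution which
starts in $\mc{U}$ is represented on $[0,\tau]$, in the chart along $F_0$, by a solution
$w$ of \eqref{eq:graph} with $|\Lambda-aJ|\le\epsilon_1$ and $\|w\|_{\X^m}\le N$.

There are $k\ge m$ and $\epsilon>0$ such that $\Psi(\cdot,0,(0,\beta))\in\mc{U}$ for all
smooth functions $\beta$ with $\|\beta\|_{H^k}\le\epsilon$. For each such $\beta$,
approximate this immersion by elements of $\mc{S}_j\cap\mc{U}$. The corresponding maps
$w_i$ satisfy $w_i(0)\to(0,\beta)$ in $C^\infty$, and so
$\|w_i^+(0)\|_{H^{k+1}}\le1$ for large $i$. Proposition \ref{prop:reg} now gives
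\[
 \|\beta\|_{H^{k+1}}\le\limsup_{i\to\infty}\|w_i\|_{\X^k([0,\tau/2])}\le C,
\]
with $C$ independent of $\beta$. This is impossible, since the smooth functions in a ball
of $H^k$ are unbounded in $H^{k+1}$. Hence each $\mc{S}_j$ is nowhere dense.
\end{proof}

\begin{remark}\label{rem:example}
In Minkowski space with $c\equiv0$, we have $H=\Delta_\gamma F$, so $f\dfn x^0\circ F$
solves $\partial_tf+|H|^{-2}\Delta_\gamma f=0$. If a smooth solution of such a backward
parabolic equation on $\Sigma\times[0,\tau]$ vanishes at $t=0$ on a nonempty open set, then
it vanishes on all of $\Sigma\times\{0\}$, by space-like unique continuation \cite{EFV}.
Thus, if a round sphere in $\{x^0=0\}$ is displaced in time by a small nonzero bump
function supported in a hemisphere, no solution starts from the resulting surface.
\end{remark}

\section{The case of a compact time interval}

On a long interval the boundary value problem of Proposition \ref{prop:bvp} may have a
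cokernel. We show that finitely many variations of the initial condition always remove it.
The statement includes the half-line, for use in the next section.

\subsection{A right inverse for the linearized operator}
\begin{proposition}\label{prop:onto}
Let $I=[0,T]$ or $[0,\infty)$. Let $L-P$ be any first-order operator in the space variables
whose coefficients are smooth with bounded derivatives of all orders, and let $L^*$ be the
formal adjoint of $L$. If $I=[0,\infty)$, assume that for some $T_0$ and all $v\in\X^0$
vanishing on $[0,T_0]$,
\begin{equation}\label{eq:end}
 \|v\|_{\Y^0}\le C\|Lv\|_{\Y^0},\qquad \|v\|_{\Y^0}\le C\|L^*v\|_{\Y^0}.
\end{equation}
Then there is a bounded linear map $\mc{R}:\Y^m\to\X^m$ such that $L\mc{R}f=f$ and
$\B\mc{R}f$ is smooth for every $f$.
\end{proposition}
\begin{proof}
For $w\in\X_0^0$ we have
\begin{equation}\label{eq:fred}
 \|w\|_{\X^0}\le C\bigl(\|Lw\|_{\Y^0}+\|w\|_{L^2(\Sigma\times I')}\bigr)
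\end{equation}
with $I'$ compact. For compact $I$ this is \eqref{eq:linreg}. On the half-line, take
$I'=[0,T_0+1]$ and combine \eqref{eq:linreg} with \eqref{eq:end} for $v=\chi w$, where
$\chi=0$ on $[0,T_0]$ and $\chi=1$ beyond $T_0+1$. The restriction map
$\X^0\to L^2(\Sigma\times I')$ is compact, so $L|_{\X^0_0}$ has closed range and
finite-dimensional kernel.

The operators $-P^*$ and $-L^*$ have the same form as $P$ and $L$ with the two components
interchanged. Their boundary operator is $\B^*\zeta\dfn(\zeta^-(0),\zeta^+(T))$, and the
boundary terms in Green's formula vanish when $\B w=0$ and $\B^*\zeta=0$. By the analogue
of \eqref{eq:fred}, the space
\[
 \mc{C}\dfn\{\zeta\in\X^0:\ L^*\zeta=0,\ \B^*\zeta=0\}
\]
is finite-dimensional.

We claim that $\mc{C}$ is the orthogonal complement of $L(\X_0^0)$ in $\Y^0$. One inclusion
is Green's formula. For the other, let $\zeta\in\Y^0$ be orthogonal to $L(\X_0^0)$. By
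Lemma \ref{lem:model}, there is $\zeta_1\in\X^{-1}$ with $\B^*\zeta_1=0$ and
$P^*\zeta_1=(P-L)^*\zeta\in\Y^{-1}$. For $w\in\X^0_0$,
\[
 \int_I\langle Pw,\zeta_1\rangle\,dt=\int_I\langle(P-L)w,\zeta\rangle\,dt
 =\int_I\langle Pw,\zeta\rangle\,dt.
\]
Since $P(\X^0_0)=\Y^0$, we get $\zeta=\zeta_1\in\Y^1$. Then $P^*\zeta\in\Y^0$, and Lemma
\ref{lem:model} gives $\zeta\in\X^0$. Thus $\zeta\in\mc{C}$.

Now let $e$ range over the smooth maps $\Sigma\times I\to\RR^2$ which are supported near
$t=0$, with no condition on $e(0)$. For $\zeta\in\mc{C}$,
\[
 \int_I\langle Le,\zeta\rangle\,dt=-\langle e(0),\zeta(0)\rangle.
\]
If this vanishes for all $e$, then $\zeta(0)=0$, and Theorem \ref{thm:ineq}, applied to
$L^*\zeta=0$ on compact subintervals, gives $\zeta\equiv0$. So the projections of the $Le$
span $\mc{C}$, and there is a finite-dimensional space $E$ of such maps with
$L(\X^0_0)+L(E)=\Y^0$.

The surjection $(w,e)\mapsto L(w+e)$ from $\X^0_0\times E$ to $\Y^0$ has finite-dimensional
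kernel, and hence a bounded right inverse $f\mapsto(w,e)$. Put $\mc{R}f\dfn w+e$. If
$f\in\Y^m$, then \eqref{eq:linreg}, applied to $Lw=f-Le$, gives
$\|\mc{R}f\|_{\X^m}\le C\|f\|_{\Y^m}$. Finally, $\B\mc{R}f=\B e$ is smooth.
\end{proof}

\subsection{Perturbation of the metric}\label{ssec:perturb}
\begin{proof}[Proof of Theorem \ref{thm:compact}]
Use the chart along $F$ defined by $g$, with $\rho$ so small that its image lies in
$\mc{K}$. In this same chart, the flow for $\gt$ takes the form \eqref{eq:graph} with
$\Phi$ replaced by a function $\Phi+\Theta$. The construction of Section \ref{ssec:graph}
depends smoothly on the $1$-jet of the metric at $\Psi(x,t,w)$. Since $m+2=n+5$, it follows
that $\|\Theta(\cdot,t,\cdot)\|_{C^{m+1}}\le C\epsilon$.

As $\Phi(\cdot,0)=0$, the equation to be solved is $Lw=Q(w)+\Theta(\cdot,z)$. It suffices
to find a fixed point of
\begin{equation}\label{eq:fixed}
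 w\longmapsto\mc{R}\bigl(Q(w)+\Theta(\cdot,z)\bigr).
\end{equation}
This map sends $0$ to an element of $\X^m$ of norm at most $C_0\epsilon$. By \eqref{eq:Q}
and \eqref{eq:Theta}, its Lipschitz constant on the ball of radius $2C_0\epsilon$ is
$O(\epsilon)$. For small $\epsilon$ it therefore has a fixed point $w$ in that ball. The
data $\B w$ are smooth, and the principal coefficients of $\Phi+\Theta$ along $w$ are
$aJ+O(\epsilon)$. By Proposition \ref{prop:reg}, $w$ is smooth on $\Sigma\times[0,T]$, and
$F_w$ is, up to reparametrization, the required solution.
\end{proof}

\section{The case of an infinite time interval}\label{sec:infinite}

Assume the hypotheses of Theorem \ref{thm:infinite}. We give $\Sigma=S^n$ its round metric,
set $r(t)\dfn Re^{t/n}$, and arrange that $\partial/\partial x^0$ is future-directed for
large $|x|$.

\subsection{The limiting equation}
Equation \eqref{eq:flow} is unchanged when the metric is multiplied by a constant. Near a
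large time $t$ we may therefore rescale the coordinates by $r(t)^{-1}$ and the metric by
$r(t)^{-2}$. On compact subsets of the cone $\{|x^0|<\theta|x|\}$ the rescaled metrics
converge smoothly to $\eta$.

Consider
\[
 \Psi_\infty(\xi,t,w)\dfn r(t)\bigl(w^-,(1+w^+)\xi\bigr),\qquad \xi\in S^n.
\]
For the metric $\eta$, this is the chart along the flow of round spheres. The corresponding
function $\Phi_\infty$ is independent of $t$ and vanishes at $z=0$. After a smooth
time-dependent reparametrization, $F(\xi,t)=\Psi_\infty(\xi,t,y(\xi,t))$ for large $t$,
where $y(\cdot,t)\to0$ in $C^\infty$. The map $y$ solves an equation of the form
\eqref{eq:graph} whose right side converges with all derivatives to $\Phi_\infty$. Hence
all space and time derivatives of $y$ tend to zero.

Now use the chart $\Psi$ along the reparametrized family $F$, with the factor $r(t)$. After
rescaling, it converges smoothly to $\Psi_\infty$. So $\Phi$ is defined for $|z|\le\rho$
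with $\rho$ independent of $t$, vanishes at $z=0$, and converges with all derivatives to
$\Phi_\infty$. In particular, the uniform bounds assumed in Section 1 hold on $[0,\infty)$,
and the coefficients of $L$ converge smoothly to those of the linearization $L_\infty$ of
$\partial_tw-\Phi_\infty$.

To compute $L_\infty$, work to first order in $w$. The surface $(w^-,(1+w^+)\xi)$ has unit
normals $\nu_+=\xi-\nabla w^+$ and $\nu_-=\partial/\partial x^0+\nabla w^-$, and
\begin{align*}
 H&=-(n-\Delta w^+-nw^+)\,\nu_++(\Delta w^-)\,\nu_-,\\
 -\frac{H}{|H|^2}&=\Bigl(\frac1n+\frac{\Delta w^++nw^+}{n^2}\Bigr)\nu_+
   -\frac{\Delta w^-}{n^2}\,\nu_-.
\end{align*}
Since $r'=r/n$, the rescaled normal velocity has components $\partial_tw^++(1+w^+)/n$ and
$\partial_tw^-+w^-/n$. Therefore
\begin{equation}\label{eq:limit}
 L_\infty w=\bigl(\partial_tw^+-n^{-2}\Delta w^+,\ \
 \partial_tw^-+n^{-2}(\Delta+n)w^-\bigr).
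\end{equation}

\subsection{Weighted estimates and conclusion}
Dilations and boosts give stationary solutions of \eqref{eq:limit}, so we introduce a
weight.

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Fix $0<\sigma<\min\{\delta,1\}/n$, and note that
$e^{\sigma t}Le^{-\sigma t}=L-\sigma$. On the eigenspace of $-\Delta$ with eigenvalue
$\lambda$, the two components of $L_\infty-\sigma$ are $\partial_t-\kappa_\pm$, where
\[
 \kappa_+=\sigma-\lambda/n^2,\qquad \kappa_-=\sigma+(\lambda-n)/n^2.
\]
Either $\lambda=0$ or $\lambda\ge n$, so $|\kappa_\pm|\ge C^{-1}(1+\lambda)$. Let
$v\in\X^0$ vanish on $[0,T_0]$, and extend it by zero to negative times. The Fourier
transform in $t$ gives
\[
 \|v\|_{\Y^2}\le C\|(L_\infty-\sigma)v\|_{\Y^0},
\]
and likewise for the adjoint. The difference $L-L_\infty$ has order two in space, contains
no time derivative, and has coefficients tending smoothly to zero. For large $T_0$ it can
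be absorbed, so $L-\sigma$ satisfies \eqref{eq:end}. By Proposition \ref{prop:onto}, $L$
has a right inverse $\mc{R}$, with smooth boundary data, which is bounded for the norms
$\|e^{\sigma t}\cdot\|_{\Y^m}$ and $\|e^{\sigma t}\cdot\|_{\X^m}$.

For some $T_1$ and all $t\ge T_1$, the image of $\Psi(\cdot,t,\cdot)$ lies in the part of
$\mc{W}$ where $|x|$ is comparable to $r(t)$. Let $\mc{K}$ be a compact neighborhood of the
image for $t\le T_1$. Define $\Theta$ as in Section \ref{ssec:perturb}. Rescaling the
hypothesis on $\gt-g$ gives
\[
 \|\Theta(\cdot,t,\cdot)\|_{C^{m+1}}\le C\epsilon\,e^{-\delta t/n},
 \qquad\text{and so}\qquad \|e^{\sigma t}\Theta(\cdot,0)\|_{\Y^m}\le C\epsilon.
\]
By the weighted forms of \eqref{eq:Q} and \eqref{eq:Theta}, the map \eqref{eq:fixed} again
has a fixed point $w$, now with $\|e^{\sigma t}w\|_{\X^m}\le C\epsilon$.

Proposition \ref{prop:reg} shows that $w$ is smooth on $S^n\times[0,\infty)$. Since $\gt$
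is asymptotically flat, all derivatives of $\Phi+\Theta$ are uniformly bounded. The same
proposition on the intervals $[t-1,t+1]$ therefore bounds each norm $\|w(t)\|_{H^k}$
uniformly for $t\ge1$. As $\|w(t)\|_{H^{m+1}}\le C\epsilon e^{-\sigma t}$, interpolation
gives $w(t)\to0$ in $C^\infty$. Hence $F_w$ is, up to reparametrization, an asymptotically
round solution in $(M,\gt)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:af}]
Apply Theorem \ref{thm:infinite} to the region $\{|x|>1/2,\ |x^0|<\theta|x|\}$ of Minkowski
space and the solution $F(\xi,t)=(0,e^{t/n}\xi)$. For $R>2R_0$, let $\gt$ be the metric on
this region with components $g_{\alpha\beta}(Rx^0,Rx)$. Then
$|\partial^k(\gt-\eta)|\le C_kR^{-\delta}|x|^{-\delta-k}$, so for large $R$ there is an
asymptotically round solution for $\gt$. Its dilation by $R$ is one for $g$.
\end{proof}

\section{A uniqueness theorem for forward-backward differential inequalities}

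It remains to prove the result used in Theorem \ref{thm:unique} and Proposition
\ref{prop:onto}. We allow any number of components.

\begin{theorem}\label{thm:ineq}
Let $I$ be a compact interval. For $1\le\alpha\le p$, let $\varepsilon_\alpha\in\{1,-1\}$,
and let $a_\alpha$ be a smooth positive definite symmetric contravariant $2$-tensor on
$\Sigma$, depending smoothly on $t\in I$. Suppose that $u=(u^1,\dots,u^p)\in\X^0(I)$
satisfies
\[
 \bigl|\partial_tu^\alpha-\varepsilon_\alpha\dv(a_\alpha\nabla u^\alpha)\bigr|
 \le N(|u|+|\nabla u|),\qquad 1\le\alpha\le p,
\]
almost everywhere, for some constant $N$. If $u(t_0)=0$ for some $t_0\in I$, then
$u\equiv0$.
\end{theorem}
\begin{proof}
Reversing time only changes the signs $\varepsilon_\alpha$, so we may assume that $I=[0,T]$
and $t_0=0$. Put $(Au)^\alpha\dfn\varepsilon_\alpha\dv(a_\alpha\nabla u^\alpha)$. Fix
$0<T_1<T_2<T$ and a smooth function $\chi:I\to[0,1]$ with $\chi=1$ on $[0,T_2]$ and
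$\chi(T)=0$. For constants $K,\lambda>0$ to be chosen, define
\[
 \omega(t)\dfn\lambda e^{-Kt},\qquad v\dfn\chi e^{\omega}u,\qquad S\dfn A+\omega'.
\]
The constants $C$, $C_1$, $C_2$ below are independent of $K$ and $\lambda$. Since
$\partial_tv-Sv=\chi e^\omega(\partial_tu-Au)+\chi'e^\omega u$, the hypothesis gives
\begin{equation}\label{eq:upper}
 \|\partial_tv-Sv\|^2\le C_1\|v\|_{H^1}^2+2|\chi'|^2e^{2\omega}\|u\|^2.
\end{equation}

The operator $S$ is symmetric. The function $\langle Sv,v\rangle$, defined through the
quadratic form of $S$, is absolutely continuous and vanishes at $0$ and $T$. Its derivative
is $2\langle Sv,\partial_tv\rangle+\omega''\|v\|^2+O(\|\nabla v\|^2)$, and
$\omega''=K|\omega'|$. Hence, after enlarging $C_1$,
\begin{equation}\label{eq:lower}
 \int_0^T\|\partial_tv-Sv\|^2\,dt\ge
 \int_0^T\bigl(\|Sv\|^2+K|\omega'|\,\|v\|^2-C_1\|v\|_{H^1}^2\bigr)\,dt.
\end{equation}

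The form $\langle Av,v\rangle$ is indefinite and does not control $\nabla v$. We pair $Av$
instead with $\hat v\dfn(\varepsilon_1v^1,\dots,\varepsilon_pv^p)$, and find
\[
 C^{-1}\|\nabla v\|^2\le-\langle Av,\hat v\rangle
 \le\|Sv\|\,\|v\|+|\omega'|\,\|v\|^2.
\]
It follows that
\begin{equation}\label{eq:absorb}
 2C_1\|v\|_{H^1}^2\le\|Sv\|^2+C_2(1+|\omega'|)\|v\|^2.
\end{equation}

Take $K=2C_2+1$, and let $\lambda$ be so large that $|\omega'|\ge1$ on $[0,T]$. Combining
\eqref{eq:upper}, \eqref{eq:lower}, and \eqref{eq:absorb}, and using that $\omega$ is
decreasing, we obtain
\[
 e^{2\omega(T_1)}\int_0^{T_1}\|u\|^2\,dt\le\int_0^T\|v\|^2\,dt
 \le2e^{2\omega(T_2)}\int_{T_2}^T|\chi'|^2\|u\|^2\,dt.
\]
As $\lambda\to\infty$, we have $\omega(T_1)-\omega(T_2)\to\infty$, so $u=0$ on $[0,T_1]$.
Since $T_1<T$ was arbitrary, $u\equiv0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for
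solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math.
\textbf{20} (1967), 207--229.

\bibitem{BHMS} H.~Bray, S.~Hayward, M.~Mars, and W.~Simon, \emph{Generalized inverse mean
curvature flows in spacetime}, Comm. Math. Phys. \textbf{272} (2007), 119--138.

\bibitem{BJ} H.~Bray and J.~Jauregui, \emph{Time flat surfaces and the monotonicity of the
spacetime Hawking mass}, arXiv:1310.8638.

\bibitem{CGM} M.~Cirant, R.~Gianni, and P.~Mannucci, \emph{Short time existence for a
general backward-forward parabolic system arising from mean-field games},
arXiv:1806.08138.

\bibitem{Ellithy} A.~Ellithy, \emph{The spacetime Penrose inequality under a quasi final
state hypothesis}, arXiv:2605.18730.

\bibitem{EFV} L.~Escauriaza, F.~J.~Fern\'andez, and S.~Vessella, \emph{Doubling properties
of caloric functions}, Appl. Anal. \textbf{85} (2006), 205--223.

\bibitem{Frauendiener} J.~Frauendiener, \emph{On the Penrose inequality}, Phys. Rev. Lett.
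\textbf{87} (2001), 101101.

\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the
Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{HW} G.~Huisken and M.~Wolff, \emph{On the evolution of hypersurfaces along their
inverse spacetime mean curvature}, arXiv:2208.05709.

\bibitem{Kotschwar} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for
the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

\bibitem{LP} M.~Lees and M.~H.~Protter, \emph{Unique continuation for parabolic
differential equations and inequalities}, Duke Math. J. \textbf{28} (1961), 369--382.

\bibitem{LM} J.-L.~Lions and B.~Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les
probl\`emes mixtes paraboliques}, Math. Scand. \textbf{8} (1960), 277--286.

\bibitem{LMcO} R.~Lockhart and R.~McOwen, \emph{Elliptic differential operators on
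noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{12} (1985),
409--447.

\bibitem{MMS} E.~Malec, M.~Mars, and W.~Simon, \emph{On the Penrose inequality for general
horizons}, Phys. Rev. Lett. \textbf{88} (2002), 121102.

\bibitem{Moore} K.~Moore, \emph{On the evolution of hypersurfaces by their inverse null
mean curvature}, J. Differential Geom. \textbf{98} (2014), 425--466.

\bibitem{Taylor} M.~E.~Taylor, \emph{Partial Differential Equations III: Nonlinear
Equations}, 2nd ed., Springer, New York, 2011.

\bibitem{Xu} H.~Xu, \emph{Uniformly area expanding flows in spacetimes}, Ph.D. thesis, Duke
University, 2014.

\end{thebibliography}

\end{document}
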